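\documentclass[11pt,leqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\ins}{\mathbin{\lrcorner}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{H\"older homeomorphisms $f$ with $Df$ of low distributional rank:\\ the sharp exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $1\leq m\leq n-1$ and $\alpha>\frac{m}{m+1}$, and put $\ell=\lfloor\frac{n-1}{m}\rfloor$. We show that a bounded open subset of $\R^n$ admits a $C^\alpha$ homeomorphism onto a subset of some Euclidean space, with all distributional minors of order $m+1$ equal to zero, if and only if $\alpha<\frac{\ell m+1}{\ell m+\ell+1}$. For rank one the threshold is $\frac{n}{2n-1}$. The examples come from convex integration. A similar count of exponents shows that, for odd $n\geq3$, the Nash--Kuiper embedding theorem fails in $C^{1,\alpha}$ as soon as $\alpha>\frac{n}{2n-1}$.
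\end{abstract}

\section{Introduction}

We determine how regular a homeomorphism can be, in the H\"older scale, when its derivative has low rank in the sense of distributions. The answer depends on the dimension of the domain as well as on the rank.

A bound on the pointwise rank does not restrict the H\"older exponent. After Hencl's homeomorphism with zero Jacobian almost everywhere \cite{He}, examples of lower rank were found by Liu and Mal\'y \cite{LM} and by Faraco, Mora-Corral and Oliva \cite{FMO}, among others. Oliva \cite{Ol} prescribed the ranks of both $Df$ and $Df^{-1}$, anywhere between $1$ and $n-2$, with $f,f^{-1}\in C^\alpha$ for any given $\alpha<1$. These results concern the almost everywhere values of the minors, which carry no topological information. The study of the distributional minors is left open in \cite{FMO}.

The minors of order $m+1$ of a $C^\alpha$ map $f:\Om\subset\R^n\to\R^N$ are well defined distributions when $\alpha>\frac m{m+1}$, see \cite{BN,Zu1}. If they all vanish, $f$ is said to have \emph{distributional rank at most $m$}. Earlier work on such maps goes in two directions.
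\begin{itemize}
\item \emph{Obstructions.} Park and Schikorra \cite{PS}, motivated by the examples above, proved that no homeomorphism of a ball into $\R^N$ has distributional rank at most $m$ if $\alpha>\frac{m+2}{m+3}$. They also treat fractional Sobolev maps. For $m=1$, Z\"ust's factorization through trees \cite{Zu2} rules out $\alpha>\frac23$. See also \cite{HMS}. These exponents do not involve $n$.
\item \emph{Constructions.} For $m=1$ the condition means that $f$ has, locally, a horizontal lift to the free Carnot group of step two. For $n=2$ and $\alpha<\frac23$, Wenger and Young \cite{WY} constructed topologically nontrivial maps of this kind, which are far from injective. H\"older maps that annihilate a given one-form are studied in \cite{Sc}.
\end{itemize}
For $1\leq m\leq n-1$ we set
\[
\ell=\left\lfloor\frac{n-1}{m}\right\rfloor,\qquad \alpha_*=\frac{\ell m+1}{\ell m+\ell+1}.
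\]
Thus $\frac m{m+1}<\alpha_*\leq\frac{m+1}{m+2}$, the second inequality is strict exactly when $n\geq 2m+1$, and $\alpha_*=\frac n{2n-1}$ if $m=1$.

\begin{thm}\label{th:exist}
Let $\Om\subset\R^n$ be bounded and open, $1\leq m\leq n-1$, $N\geq m+1$ and $\frac m{m+1}<\alpha<\alpha_*$. For every continuous $g:\overline\Om\to\R^N$ and every $\sigma>0$ there is $f\in C^\alpha(\overline\Om,\R^N)$ with the following properties:
\begin{enumerate}[i)]
\item $|f-g|<\sigma$ on $\overline\Om$.
\item $f$ has distributional rank at most $m$.
\item If $N>2n/\alpha_*$, for instance if $N\geq4n$, then $f$ is a homeomorphism of $\overline\Om$ onto its image.
\end{enumerate}
\end{thm}

The exponent is optimal for every $n$ and $m$, and it is not attained.

\begin{thm}\label{th:sharp}
Let $\Om\subset\R^n$ be open and nonempty, $1\leq m\leq n-1$ and $N\geq m+1$. No injective continuous map $\Om\to\R^N$ is a locally uniform limit of $C^{\alpha_*}$ maps of distributional rank at most $m$. In particular, a $C^{\alpha_*}$ map of distributional rank at most $m$ is not injective on any nonempty open set.
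\end{thm}

For example, take $n=N=3$ and $\alpha>\frac12$. Then $C^\alpha$ maps with vanishing distributional cofactor matrix can approximate the identity if and only if $\alpha<\frac35$, and no $C^{3/5}$ homeomorphism has vanishing cofactor matrix. Theorem \ref{th:exist} gives injectivity only for large $N$. We do not know whether its maps can be made injective when $N=n$ and $m\leq n-2$.

The exponent $\frac n{2n-1}$ arises from a Jacobian with one large factor and $n-1$ small ones. The same structure occurs for isometric embeddings. By the theorem of Nash and Kuiper \cite{Na,Ku}, every strictly short embedding of a closed Riemannian $n$-manifold in $\R^{n+1}$ is a uniform limit of $C^1$ isometric embeddings. This remains true in $C^{1,\alpha}$ for small $\alpha$, and it is false for surfaces if $\alpha>\frac23$ \cite{Bo,CDS}. Gromov has suggested that $\frac12$ is the critical value \cite{Gr2}, and $\frac12$ is known to be critical for certain problems with boundary conditions \cite{DI,CI}. We are not aware of an earlier obstruction below $\frac23$ on a closed manifold.

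\begin{thm}\label{th:NK}
Let $n\geq3$ be odd, $\frac n{2n-1}<\alpha\leq 1$, and give $S^1\times S^{n-1}$ the product of the unit round metrics. The strictly short embedding
\[
u_0(t,\omega)=\tfrac14\bigl((2+\cos t)\,\omega,\ \sin t\bigr)\in\R^n\times\R
\]
is not a uniform limit of $C^{1,\alpha}$ isometric embeddings.
\end{thm}

Hence there is no $\alpha>\frac12$ for which the Nash--Kuiper theorem holds in $C^{1,\alpha}$ in all dimensions.

The proof of Theorem \ref{th:exist} is an iteration in the style of Nash \cite{Na,CDS}, run on a primitive of the minors. It borrows the concentration on tubes from Daneri and Sz\'ekelyhidi \cite{DS}. Saving steps by integration by parts is familiar from \cite{CHI}. The proof of Theorem \ref{th:sharp} replaces a closed form by a cohomologous one with many small factors, an idea used for Carnot groups in \cite{Gr1,BKP}. The new ingredients are an identity that produces $\ell$ small factors (Lemma \ref{le:identity}), an argument for the endpoint (Lemma \ref{le:endpoint}), and a stage that needs only $\ell$ oscillatory steps (Proposition \ref{pr:stage}).

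Section \ref{se:notation} fixes the notation. Theorems \ref{th:sharp} and \ref{th:NK} are proved in Section \ref{se:limit}. Section \ref{se:three} describes the construction informally for $n=3$ and $m=1$, and Section \ref{se:proof} carries it out in general.

\section{General notation}\label{se:notation}

We write $k=m+1$ and $p=\ell m+1$, so that $p\leq n$. The exponent $\alpha_*$ is characterized by
\begin{equation}\label{eq:crit}
(\alpha_*-1)+\ell(k\alpha_*-m)=0,\qquad\text{that is,}\qquad (\ell k+1)\alpha_*=p .
\end{equation}
The supremum norm is $\|\cdot\|$. The constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $n$, $m$ and $N$, unless more is said. We fix $\rho\in C_c^\infty(B(0,1))$ with $\rho\geq0$ and $\int\rho=1$, and let $f_t=f*\rho_t$ be the mollification of $f$ at scale $t$.

We multiply differential forms and vectors in a single exterior algebra, generated by the anticommuting symbols $dx_1,\dots,dx_n,e_1,\dots,e_N$, and we usually omit the wedge. A \emph{form of type $(i,j)$} is a sum $\sum a_{IJ}(x)\,dx_I\,e_J$ over index sets with $\#I=i$ and $\#J=j$. Its parity is that of $i+j$, and even forms commute with all forms. We use three odd derivations:
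\begin{itemize}
\item $d=\sum_i dx_i\,\partial_i$;
\item for $z\in\R^n$, the contraction given by $z\ins dx_i=z_i$ and $z\ins e_a=0$;
\item the contraction given by $\iota_ae_b=\delta_{ab}$ and $\iota_a dx_i=0$, which anticommutes with $d$.
\end{itemize}
The Leibniz rule and Stokes' theorem hold for continuous forms with continuous distributional differential, as one sees by mollification. For the same reason such forms can be restricted to affine subspaces.

A map $f$ into $\R^N$ is identified with the form $\sum f_ae_a$. For smooth $f$, the form $df$ is even, and the coefficients of $(df)^k$ are $\pm k!$ times the minors of order $k$ of $Df$. By the binomial theorem,
\begin{equation}\label{eq:Gamma}
(df+dv)^k-(df)^k=d\,\Gamma(f,v),\qquad \Gamma(f,v)=\sum_{i=0}^m\binom k{i+1}\,v\,(dv)^i(df)^{m-i}.
\end{equation}

Now let $f\in C^\alpha$ with $\alpha>m/k$, and let $[f]_\alpha$ be its H\"older seminorm. At points whose distance to the boundary exceeds $t$, put
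\[
\theta_t=k\int_0^t(\partial_sf_s)\,(df_s)^m\,ds .
\]
This is a continuous form of type $(m,k)$, because
\begin{equation}\label{eq:moll}
|\partial_tf_t|+|Df_t|\lesssim[f]_\alpha\,t^{\alpha-1},\qquad |\theta_t|\lesssim\frac{[f]_\alpha^k}{k\alpha-m}\,t^{k\alpha-m}.
\end{equation}
Since $\partial_s(df_s)^k=k\,d\bigl((\partial_sf_s)(df_s)^m\bigr)$, we have, in the sense of distributions,
\begin{equation}\label{eq:M}
M(f):=\lim_{s\to0}(df_s)^k=(df_t)^k-d\theta_t .
\end{equation}

\begin{defn}
The map $f$ has distributional rank at most $m$ if $M(f)=0$.
\end{defn}

By \eqref{eq:M} and the multilinear version of \eqref{eq:moll}, $M$ is continuous under convergence in $C^\alpha$. For smooth $f$ it equals $(df)^k$. If $M(f)=0$, then $M(Bf)=0$ for every linear map $B$.

\section{Limitations to the H\"older exponent}\label{se:limit}

We begin with the identity behind Theorem \ref{th:sharp}. Let $F$ be a smooth map from an open subset of a Euclidean space to $\R^N$, let $W=dF$, and let $\theta$ be a continuous form of type $(m,k)$ with $d\theta=W^k$. For a $p$-covector $\omega$ of $\R^N$ and a form $X=\sum_J X_Je_J$ of type $(i,p)$, write $\langle\omega,X\rangle=\sum_J\omega(e_J)X_J$, which is an ordinary $i$-form.

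For $a=(a_1,\dots,a_j)\in\{1,\dots,N\}^j$, put $\partial^a=\partial_{a_1}\cdots\partial_{a_j}$ and $\theta^a=(\iota_{a_1}\theta)\cdots(\iota_{a_j}\theta)$. Given a smooth $p$-form $\kappa$ on $\R^N$, define
\begin{align*}
T_j(\kappa)&=\sum_{a\in\{1,\dots,N\}^j}\bigl\langle(\partial^a\kappa)\circ F,\ W^{p-jm}\,\theta^a\bigr\rangle,&&0\leq j\leq\ell,\\
Q_j(\kappa)&=\sum_{a\in\{1,\dots,N\}^j}\bigl\langle(\partial^a\kappa)\circ F,\ \theta\,W^{(\ell-j-1)m}\,\theta^a\bigr\rangle,&&0\leq j\leq\ell-1.
\end{align*}
These are ordinary forms of degrees $p$ and $p-1$. We have $T_0(\kappa)=\pm p!\,F^*\kappa$, whereas $T_\ell(\kappa)$ contains one factor $W$ and $\ell$ factors $\theta$.

A \emph{plane wave} is a form $e^{\xi\cdot y}\,\omega$ with $\omega=\xi\wedge\omega'$, where $\xi$ is a constant covector and $\omega'$ is a constant $(p-1)$-covector. We will use the following fact twice.
\begin{equation}\label{eq:jets}
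\parbox{0.82\textwidth}{At any point of $\R^N$, every finite jet of a closed $p$-form is the jet of a finite sum of plane waves.}
\end{equation}
Indeed, a linear functional on jets that annihilates all the exponentials $e^{\xi\cdot y}$ corresponds to the zero polynomial in $\xi$. Hence every finite jet of a primitive of the form is that of a sum of terms $e^{\xi\cdot y}\omega'$, and it remains to differentiate.

\begin{lem}\label{le:identity}
There are constants $c\neq0$ and $c_0,\dots,c_{\ell-1}$, depending only on $\ell$ and $m$, such that for every smooth closed $p$-form $\kappa$ on $\R^N$,
\[
T_\ell(\kappa)=c\,F^*\kappa+\sum_{j=0}^{\ell-1}c_j\,dQ_j(\kappa).
\]
\end{lem}

\begin{proof}
Let $0\leq j\leq\ell-1$ and $s=(\ell-j-1)m$. It suffices to prove that
\begin{equation}\label{eq:rec}
dQ_j(\kappa)=\frac1{s+1}\,T_{j+1}(\kappa)+\Bigl(1+\frac{jk}{s+k}\Bigr)T_j(\kappa),
\end{equation}
because both coefficients are nonzero. Once $dQ_j$ is expanded by the Leibniz rule, \eqref{eq:rec} at a point $x$ is a linear condition on a finite jet of $\kappa$ at $F(x)$. By \eqref{eq:jets} we may assume that $\kappa=e^{\xi\cdot y}\omega$ is a plane wave.

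Put $u=\xi\cdot F$, $\iota=\sum_a\xi_a\iota_a$ and $\Theta=\iota\theta$. The form $\theta$ is odd, $W$ and $\Theta$ are even, and
\[
\iota W=-du,\qquad\iota\Theta=0,\qquad d\Theta=-\iota(W^k)=k\,du\,W^m .
\]
Moreover,
\[
Q_j=\langle\omega,e^u\theta W^s\Theta^j\rangle,\qquad T_j=\langle\omega,e^uW^{s+k}\Theta^j\rangle,\qquad T_{j+1}=\langle\omega,e^uW^{s+1}\Theta^{j+1}\rangle .
\]
The Leibniz rule gives
\begin{equation}\label{eq:leib}
d\bigl(e^u\theta W^s\Theta^j\bigr)=e^u\bigl(du\,\theta W^s\Theta^j+W^{s+k}\Theta^j+jk\,du\,\theta W^{s+m}\Theta^{j-1}\bigr),
\end{equation}
where the last term is absent if $j=0$. For integers $a,b\geq0$ we also have
\[
\iota\bigl(\theta W^{a+1}\Theta^b\bigr)=W^{a+1}\Theta^{b+1}-(a+1)\,du\,\theta W^a\Theta^b .
\]
Since $\xi\wedge\omega=0$, the pairing with $\omega$ vanishes on the image of $\iota$. So, inside this pairing, $du\,\theta W^a\Theta^b$ may be replaced by $\frac1{a+1}W^{a+1}\Theta^{b+1}$. Doing this in the first and third terms of \eqref{eq:leib} yields \eqref{eq:rec}.
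\end{proof}

Now let $f\in C^{\alpha_*}(\Om,\R^N)$ satisfy $M(f)=0$, and let $D\subset\Om$ be a closed ball in a $p$-dimensional affine subspace. For $x$ near $D$ and small $t>0$, set $F(x,t)=f_t(x)$. Regard $\theta(x,t)=\theta_t(x)$ as a form in the variables $(x,t)$ that does not contain $dt$. By \eqref{eq:M},
\[
d\theta=(df_t)^k+k\,dt\,(\partial_tf_t)(df_t)^m=(dF)^k,
\]
so Lemma \ref{le:identity} applies. By \eqref{eq:crit} and \eqref{eq:moll}, the product $|W|\,|\theta|^\ell$ is bounded. If $f$ had a larger H\"older exponent, this product would tend to zero with $t$ and the next lemma would be immediate.

\begin{lem}\label{le:endpoint}
There is a sequence $t_i\to0$ such that $\int_{D\times\{t_i\}}T_\ell(\kappa)\to0$ for every smooth closed $p$-form $\kappa$ on $\R^N$.
\end{lem}

\begin{proof}
Write $\alpha=\alpha_*$ and identify the affine span of $D$ with $\R^p$. Choose $t_i\to0$ so that, for every $a\in\{1,\dots,N\}^\ell$, the restriction of $W\theta^a$ to $D\times\{t_i\}$ converges weakly$^*$ in $L^\infty(D)$ to a form $\mu^a$. The integrals in the statement converge to
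\[
\int_D\sum_a\bigl\langle(\partial^a\kappa)\circ f,\mu^a\bigr\rangle .
\]
We show that the integrand vanishes at each interior point $x_0$ of $D$ that is a Lebesgue point of all the $\mu^a$. Fix a plane wave $e^{\xi\cdot y}\omega$, with $\omega=\xi\wedge\omega'$, and define a function $\mu$ by
\[
\mu\,dx_1\cdots dx_p=\sum_a\xi_{a_1}\cdots\xi_{a_\ell}\langle\omega,\mu^a\rangle .
\]
By \eqref{eq:jets} it is enough to prove that $\mu(x_0)=0$. Below, $C$ may depend on $f$ and on the plane wave, but not on $h$ or $\zeta$.

For small $h>0$ let $\Phi(z,\tau)=(x_0+hz,h\tau)$, where $z\in\R^p$, and set
\[
\widehat F=h^{-\alpha}\bigl(F\circ\Phi-f(x_0)\bigr),\quad\widehat\theta=h^{-k\alpha}\Phi^*\theta,\quad U_h(z)=h^{-\alpha}\,\xi\cdot\bigl(f(x_0+hz)-f(x_0)\bigr).
\]
Then $d\widehat\theta=(d\widehat F)^k$, and for $0<\tau\leq1$ we have
\begin{equation}\label{eq:hat}
|D\widehat F|\leq C\tau^{\alpha-1},\qquad|\widehat\theta|\leq C\tau^{k\alpha-m},\qquad|\xi\cdot\widehat F(z,\tau)-U_h(z)|\leq C\tau^\alpha .
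\end{equation}
Let $\widehat T$ be the form $T_\ell$ built from $\widehat F$, $\widehat\theta$ and the plane wave. By \eqref{eq:crit} and \eqref{eq:hat}, $|\widehat T|\leq Ce^{U_h}$ for $0<\tau\leq1$. The plane wave is the differential of $e^{\xi\cdot y}\omega'$. Therefore Lemma \ref{le:identity} gives $\widehat T=dR$, where $R$ is $e^{\xi\cdot\widehat F}$ times a fixed polynomial in the coefficients of $d\widehat F$ and $\widehat\theta$. In particular $|R|\leq Ce^{U_h}$ at $\tau=1$.

Let $\zeta\in C_c^\infty(\R^p)$, and take $h$ so small that $x_0+h\supp\zeta\subset D$. For $0<s<1$, Stokes' theorem gives
\[
\Bigl|\int_{\{\tau=s\}}\zeta\,\widehat T\Bigr|\leq\Bigl|\int_{\{\tau=1\}}d\zeta\wedge R\Bigr|+\Bigl|\int_{\{s<\tau<1\}}d\zeta\wedge\widehat T\Bigr|\leq C\int|D\zeta|\,e^{U_h}\,dz .
\]
Since $(\ell k+1)\alpha=p$, the coefficients of $d\widehat F\,\widehat\theta^a$ at $(z,\tau)$ are exactly those of $W\theta^a$ at $\Phi(z,\tau)$. Taking $s=t_i/h$ and letting $i\to\infty$, we get
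\[
\Bigl|\int\zeta(z)\,e^{U_h(z)}\mu(x_0+hz)\,dz\Bigr|\leq C\int|D\zeta|\,e^{U_h}\,dz .
\]
By the Arzel\`a--Ascoli theorem, along some sequence $h\to0$ the functions $U_h$ converge locally uniformly to a function $U$ with $|U(z)|\leq C|z|^\alpha$. As $x_0$ is a Lebesgue point,
\[
|\mu(x_0)|\,\Bigl|\int\zeta\,e^U\,dz\Bigr|\leq C\int|D\zeta|\,e^U\,dz\qquad\text{for all }\zeta\in C_c^\infty(\R^p).
\]
Because $\alpha<1$, this extends by approximation to $\zeta(z)=e^{-\delta|z|}$ for any $\delta>0$. It follows that $|\mu(x_0)|\leq C\delta$, and hence $\mu(x_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
Let $g:\Om\to\R^N$ be continuous and injective. Take $D\subset\Om$ as above and identify it with the unit ball of $\R^p$. Extend the inverse of $g|_{\partial D}$ by Tietze's theorem and smooth the extension. This gives a smooth $H:\R^N\to\R^p$ with $|H(g(x))-x|<\frac14$ on $\partial D$. Choose $\phi\in C_c^\infty(B(0,\frac14))$ with $\int\phi=1$, and let $\kappa=H^*(\phi\,dz_1\cdots dz_p)$. This form is closed.

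Suppose that $f\in C^{\alpha_*}$ satisfies $M(f)=0$ and is so close to $g$ that $|H(f(x))-x|<\frac12$ on $\partial D$. For small $t$ the same inequality holds for $f_t$. Then $\kappa$ vanishes near $f_t(\partial D)$, and $H\circ f_t|_D$ has degree one over $B(0,\frac14)$. Hence the forms $Q_j(\kappa)$ vanish on $\partial D\times\{t\}$, and $\int_Df_t^*\kappa=1$. By Lemma \ref{le:identity},
\[
\int_{D\times\{t\}}T_\ell(\kappa)=c\neq0\qquad\text{for all small }t.
\]
This contradicts Lemma \ref{le:endpoint}.
\end{proof}

For isometric embeddings no identity is needed, since a map whose Jacobian has $n-1$ small factors is already at hand.

\begin{proof}[Proof of Theorem \ref{th:NK}]
For a $C^1$ embedding $u:S^1\times S^{n-1}\to\R^{n+1}$, consider the maps into $S^n$
\[
G^\sigma(t,\omega)=\frac{u(t+\sigma,\omega)-u(t,\omega)}{|u(t+\sigma,\omega)-u(t,\omega)|}\quad(0<\sigma\leq\pi),\qquad G=G^0=\frac{\partial_tu}{|\partial_tu|}.
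\]
They form a homotopy, so $\deg G=\deg G^\pi$. For $u=u_0$ we have $G^\pi=-(\omega\cos t,\sin t)$. A point of $S^n$ other than the poles has two preimages, both regular. They are exchanged by the symmetry $(t,\omega)\mapsto(\pi-t,-\omega)$ of $G^\pi$, which preserves orientation because $n$ is odd. So the degree is $\pm2$. Since $G^\pi$ depends continuously on $u$ in the uniform norm, $\deg G=\pm2$ for every $C^1$ embedding uniformly close to $u_0$.

It remains to prove that $\deg G=0$ if $u$ is isometric and of class $C^{1,\alpha}$. In that case $G=\partial_tu$. Constants may now depend on $u$. We work in a product chart with $x_1=t$, where the metric satisfies $g_{1j}=\delta_{1j}$ and $\partial_1g_{ij}=0$, and we mollify at scale $s$.

For $a,b\in C^\alpha$ one has $D\bigl(a_sb_s-(ab)_s\bigr)=O(s^{2\alpha-1})$. This is the commutator estimate of \cite{CDS}, and it follows by subtracting from $a$ and $b$ their values at the point in question. Applying it to $g^s_{ij}=\partial_iu_s\cdot\partial_ju_s$, we obtain
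\[
2\,\partial_iG_s\cdot\partial_ju_s=\partial_ig^s_{1j}+\partial_1g^s_{ij}-\partial_jg^s_{1i}=O(s^{2\alpha-1}).
\]
As $DG_s=O(s^{\alpha-1})$ and $Du_s-Du=O(s^\alpha)$, also $\partial_iG_s\cdot\partial_ju=O(s^{2\alpha-1})$.

Glue the local mollifications $G_s$ with a fixed partition of unity, and call the result $\widetilde G$. Then $\widetilde G-G=O(s^\alpha)$, and the derivatives of the partition contribute $O(s^\alpha)$ to $D\widetilde G$. Thus the part of $D\widetilde G$ tangent to the image of $u$ is $O(s^{2\alpha-1})$. Its normal part has rank at most one and is $O(s^{\alpha-1})$. The Jacobian of $\widetilde G/|\widetilde G|$ is therefore
\[
O\bigl(s^{\alpha-1+(n-1)(2\alpha-1)}\bigr)=O\bigl(s^{(2n-1)\alpha-n}\bigr),
\]
which tends to zero uniformly. For small $s$ this map is homotopic to $G$, so $\deg G=0$.
\end{proof}

\section{The construction in dimension three}\label{se:three}

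Here we explain how the exponent $\frac35$ appears in the construction when $n=3$ and $m=1$. The discussion is informal, and nothing in it is used later.

Suppose that $(df)^2=d\beta$, with $Df$ and $\beta$ of size one. The aim is to reduce $\beta$ by a large factor $K$. A perturbation of $f$ of size one first allows us to remove the $dx_1$ component of $\beta$. This costs only a constant, since no gain is asked of it. There remain the components along $dx_2$ and $dx_3$.

To cancel a term $a(x)\,dx_2\,e_ie_j$, add to $f$ the loop
\[
v=r\bigl(a\cos(\lambda x_2)\,e_i+\sin(\lambda x_2)\,e_j\bigr),\qquad r^2\lambda=1 .
\]
Then $v\,dv=-a\,dx_2\,e_ie_j+O(r^2)$, and the other term of $\Gamma(f,v)$ is $O(r\|Df\|)$. To make the latter $O(1/K)$ we take $r=(K\|Df\|)^{-1}$. The new gradient then has size $r\lambda=K\|Df\|$. All the terms containing $dx_2$ can be treated at once, and a second step treats those containing $dx_3$.

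So one stage divides $\beta$ by $K$ and multiplies $Df$ by $K^2$. After $q$ stages the gradient has size $K^{2q}$, the primitive has size $K^{-q}$, and the next perturbation has amplitude about $K^{-3q}$. The $C^\alpha$ norms of the perturbations are summable if $2\alpha<3(1-\alpha)$, that is, if $\alpha<\frac35$.

For general $m$ there are $\binom{n-1}m$ components to cancel. We will concentrate them on tubes, at most $\ell$ of which meet at any point, and cancel them in $\ell$ steps.

\section{Proof of Theorem \ref{th:exist}}\label{se:proof}

In this section maps and forms are defined on all of $\R^n$. A \emph{pair} $(f,\beta)$ consists of a smooth map $f:\R^n\to\R^N$ and a smooth form $\beta$ of type $(m,k)$ with $d\beta=(df)^k$. By \eqref{eq:Gamma}, if $(f,\beta)$ is a pair, so is $(f+v,\ \beta+\Gamma(f,v)-d\eta)$ for every smooth map $v$ and every smooth $\eta$ of type $(m-1,k)$.

We call a function or a form \emph{tame} if, for each $j\geq0$, its derivatives of order $j$ are bounded by a constant depending only on $n$, $m$, $N$ and $j$. The first lemma reduces matters to tame data.

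\begin{lem}\label{le:smooth}
If $(f,\beta)$ is a pair with $\|Df\|\leq1$ and $\|\beta\|\leq1$, there is a pair $(g,\gamma)$ such that $\|g-f\|\leq1$ and both $Dg$ and $\gamma$ are tame.
\end{lem}

\begin{proof}
Let $g=f*\rho$ and $\beta_1=\beta+\Gamma(f,g-f)$. Then $Dg$ is tame, $\|\beta_1\|\lesssim1$ and $d\beta_1=(dg)^k$. For a form $X$ put
\[
PX(x)=\int\rho(z)\int_0^1(z\ins X)(x-tz)\,dt\,dz .
\]
Cartan's formula gives $\beta_1-\beta_1*\rho=dP\beta_1+Pd\beta_1$. Hence $\gamma=\beta_1*\rho+P\bigl((dg)^k\bigr)$ satisfies $d\gamma=d\beta_1$. Both of its terms are tame.
\end{proof}

Next we remove one direction from $\beta$. This can be done exactly, because the minors are affine in each single component of the map.

\begin{lem}\label{le:gauge}
If $(f,\beta)$ is a pair with $Df$ and $\beta$ tame, there is a pair $(g,\gamma)$ such that $g-f$ and $\gamma$ are tame and $\gamma$ does not contain $dx_1$.
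\end{lem}

\begin{proof}
Write $x=(t,x')\in\R\times\R^{n-1}$. Let $E$ be the Euclidean space with orthonormal basis $dx_Ie_J$, where $I\subset\{2,\dots,n\}$, $\#I=m-1$ and $\#J=m$. Up to a nonzero factor, $dx_Ie_J$ equals $\partial_t\ins(dv_{IJ})^m$ for the linear map
\[
v_{IJ}=t\,e_{j_1}+x_{i_1}e_{j_2}+\dots+x_{i_{m-1}}e_{j_m}.
\]
Cover $\R^{n-1}/\Z^{n-1}$ by finitely many open cubes $U$ of side $\frac12$. For each $a\in\{1,\dots,N\}$ and each $(U,I,J)$, choose a nondegenerate closed interval in $(\frac{a-1}N,\frac aN)$, all these intervals being disjoint. Fix a smooth $\Z^n$-periodic map $v$ that equals $v_{IJ}$ on the product of each such interval with its cube $U$. Fix also nonnegative $\chi_a\in C_c^\infty(\frac{a-1}N,\frac aN)$, positive on the intervals chosen for $a$. For every $a$ and $x'$, the values of $\partial_t\ins(dv)^m$ at the points $(t,x')$ with $\chi_a(t)>0$ span $E$.

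For a constant $A\geq1$ put $F=f+Av$ and
\[
S=\partial_t\ins(dF)^m=A^m\bigl(\partial_t\ins(dv)^m+O(1/A)\bigr).
\]
By periodicity and compactness we can fix $A\lesssim1$ so that the operators on $E$
\[
G_{a,i}(x')=\int_i^{i+1}\chi_a(t-i)\,S(t,x')\otimes S(t,x')\,dt\qquad(i\in\Z)
\]
are uniformly positive definite. Their inverses are then tame. The form $\beta_1=\beta+\Gamma(f,Av)$ is tame too, and we can write
\[
\int_i^{i+1}(\partial_t\ins\beta_1)(t,x')\,dt=\sum_{a=1}^Ne_a\,b_{a,i}(x')
\]
with tame $E$-valued functions $b_{a,i}$. Define the tame map
\[
w(t,x')=\frac1k\sum_{a,i}\chi_a(t-i)\,\bigl(S(t,x')\cdot G_{a,i}(x')^{-1}b_{a,i}(x')\bigr)\,e_a .
\]
Near any point, $w$ is a multiple of a single $e_a$. Thus $w\,dw=0$ and $\Gamma(F,w)=k\,w\,(dF)^m$. It follows that
\[
\int_i^{i+1}\partial_t\ins\Gamma(F,w)\,dt=-k\int_i^{i+1}w\,S\,dt=-\sum_ae_a\,b_{a,i}.
\]
Let $\beta_2=\beta_1+\Gamma(F,w)$. Then $\partial_t\ins\beta_2$ has zero integral over each segment $[i,i+1]\times\{x'\}$, and so
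\[
\eta(t,x')=\int_0^t(\partial_t\ins\beta_2)(s,x')\,ds
\]
is tame. Since $\eta$ does not contain $dt$, we have $\partial_t\ins d\eta=\partial_t\ins\beta_2$. Take $g=F+w$ and $\gamma=\beta_2-d\eta$.
\end{proof}

Let $\mathcal I$ be the family of subsets of $\{2,\dots,n\}$ with $m$ elements. The following lemma distributes the corresponding components among $\ell$ layers.

\begin{lem}\label{le:layers}
There are smooth $\Z^n$-periodic functions $\psi_{I,s}$, for $I\in\mathcal I$ and $1\leq s\leq\ell$, and smooth $\Z^n$-periodic $(m-1)$-forms $\eta_I$, such that:
\begin{enumerate}[a)]
\item for each $s$, the functions $\psi_{I,s}$ have pairwise disjoint supports;
\item $dx_I=\sum_{s=1}^\ell\psi_{I,s}\,dx_I+d\eta_I$ for each $I$.
\end{enumerate}
\end{lem}

\begin{proof}
We work on $\R^n/\Z^n$. Enumerate $\mathcal I=\{I_1,\dots,I_q\}$. Choose $c_1,\dots,c_q\in\R/\Z$ and small radii $0<r_0<\dots<r_q$ such that the closed arcs of radius $r_q$ about the points $c_a$ are disjoint. Consider the tubes
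\[
Z_a(r)=\{x:\dist(x_i,c_a)\leq r\text{ for all }i\in I_a\}.
\]
If $a\neq b$ and $Z_a(r_q)$ meets $Z_b(r_q)$, then $I_a\cap I_b=\emptyset$. Hence no point lies in more than $\lfloor\frac{n-1}m\rfloor=\ell$ of the tubes $Z_a(r_q)$.

Let $\psi_b$ be a smooth function of the variables $x_i$, $i\in I_b$, with mean one and support in $Z_b(r_0)$. The form $(1-\psi_b)\,dx_{I_b}$ has top degree and zero integral on an $m$-torus, so it equals $d\eta_{I_b}$ for some periodic $\eta_{I_b}$.

For $a<b$ take a smooth $\chi_{a,b}$ supported in $Z_a(r_b)$ and equal to $1$ near $Z_a(r_{b-1})$. For $S\subset\{1,\dots,b-1\}$ put
\[
\psi_b^S=\psi_b\prod_{a\in S}\chi_{a,b}\prod_{a<b,\ a\notin S}(1-\chi_{a,b}),\qquad\text{and let}\qquad\psi_{I_b,s}=\sum_{\#S=s-1}\psi_b^S .
\]
We have $\sum_S\psi_b^S=\psi_b$, and $\psi_b^S=0$ if $\#S\geq\ell$. This proves b).

Suppose that $x\in\supp\psi_b^S\cap\supp\psi_{b'}^{S'}$ with $b<b'$. For each $a\in S\cup\{b\}$ we have $x\in Z_a(r_b)\subset Z_a(r_{b'-1})$. So $\chi_{a,b'}=1$ near $x$, which forces $a\in S'$. Therefore $\#S'>\#S$, and a) follows.
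\end{proof}

Each layer is cancelled by one oscillation. For a form $\eta$, the notation $\eta(\lambda x)$ means that the coefficients are evaluated at $\lambda x$, while the differentials are not rescaled.

\begin{lem}\label{le:step}
Let $K,L\geq1$, and let $f$ be smooth with $\|Df\|\leq L$. For $I\in\mathcal I$ let $a_I=\sum_{\#J=k}a_{IJ}e_J$ be a smooth form of type $(0,k)$, and let $\chi_I$ be a smooth function equal to $1$ on $\supp a_I$. Assume that the $\chi_I$ have pairwise disjoint supports and that
\[
\|a_I\|+\|\chi_I\|\lesssim1,\qquad\|Da_I\|+\|D\chi_I\|\lesssim K .
\]
Then there are a smooth map $v$ and a smooth form $\eta$ such that
\[
\|v\|\lesssim1,\qquad\|Dv\|\lesssim KL,\qquad\Bigl\|\sum_Idx_I\,a_I+\Gamma(f,v)-d\eta\Bigr\|\lesssim\frac1K .
\]
\end{lem}

\begin{proof}
For $\#J=k$ let $\R^J$ be the span of the vectors $e_j$, $j\in J$. Fix smooth maps $V_J:\R^m/\Z^m\to\R^J$ with pairwise disjoint supports, and smooth periodic forms $\zeta_J$, such that
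\begin{equation}\label{eq:block}
V_J\,(dV_J)^m=-dz_1\cdots dz_m\,e_J+d\zeta_J .
\end{equation}
To find $V_J$, start from a map of degree one onto a round sphere through the origin of $\R^J$, equal to $0$ outside a small ball. By Stokes' theorem, the mean of the left side of \eqref{eq:block} is then a nonzero multiple of $dz_1\cdots dz_m\,e_J$. Multiplying one component of the map by a suitable constant makes this multiple $-1$, which gives \eqref{eq:block}.

Let $R_{IJ}(x)$ be the linear map of $\R^J$ that multiplies the first basis vector by $a_{IJ}(x)$ and the others by $\chi_I(x)$. Its determinant is $a_{IJ}(x)$. With $x_I=(x_i)_{i\in I}$, set
\[
v(x)=r\sum_{I,J}R_{IJ}(x)\,V_J(\lambda x_I),\qquad r=(KL)^{-m},\qquad\lambda=(KL)^k .
\]
The summands have disjoint supports. Split $dv=X+Y$, where $X$ collects the derivatives of $V_J(\lambda x_I)$ and $Y$ those of $R_{IJ}$. Then
\[
\|v\|\lesssim r,\qquad\|X\|\lesssim r\lambda=KL,\qquad\|Y\|\lesssim rK\leq L .
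\]
Every term of $\Gamma(f,v)$ other than $vX^m$ contains $Y$ or $df$, so it is $O\bigl(r(KL)^{m-1}L\bigr)=O(1/K)$. Since $r^k\lambda^m=1$, \eqref{eq:block} gives
\[
vX^m=\sum_{I,J}a_{IJ}\Bigl(-dx_I\,e_J+\lambda^{-1}d\bigl[\zeta_J(\lambda x_I)\bigr]\Bigr),
\]
where $dz_1,\dots,dz_m$ are replaced by the $dx_i$, $i\in I$. For $\eta=\lambda^{-1}\sum_{I,J}a_{IJ}\,\zeta_J(\lambda x_I)$, the right side equals $-\sum_Idx_I\,a_I+d\eta+O(K/\lambda)$. Finally, $K/\lambda\leq1/K$ because $k\geq2$.
\end{proof}

Together, the four lemmas give one stage of the iteration.

\begin{prop}\label{pr:stage}
There is $C_0=C_0(n,m,N)\geq1$ with the following property. Let $L,\ve>0$ and $K\geq1$, and let $(f,\beta)$ be a pair with $\|Df\|\leq L$ and $\|\beta\|\leq\ve$. Then there is a pair $(g,\gamma)$ with
\[
\|g-f\|\leq C_0\,\ve L^{-m},\qquad\|Dg\|\leq C_0K^\ell L,\qquad\|\gamma\|\leq C_0\,\ve/K .
\]
\end{prop}

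\begin{proof}
Put $h=\ve L^{-k}$. The map $f(hx)/(Lh)$ and the form $\beta(hx)/\ve$ again form a pair, so we may assume that $L=\ve=1$. By Lemmas \ref{le:smooth} and \ref{le:gauge}, after changing $f$ by $O(1)$ we may suppose instead that $Df$ is tame and that $\beta=\sum_{I\in\mathcal I}dx_I\,b_I$ with tame $b_I$. By Lemma \ref{le:layers} b),
\begin{equation}\label{eq:split}
\beta=\sum_{s=1}^\ell\sum_Idx_I\,\psi_{I,s}(Kx)\,b_I+d\Bigl(K^{-1}\sum_I\eta_I(Kx)\,b_I\Bigr)+O(1/K).
\end{equation}
By Lemma \ref{le:layers} a), we can fix smooth periodic functions $\chi_{I,s}$, equal to $1$ on $\supp\psi_{I,s}$, whose supports are pairwise disjoint for each $s$.

Let $f^0=f$. For $s=1,\dots,\ell$, apply Lemma \ref{le:step} to $f^{s-1}$, with $a_I=\psi_{I,s}(Kx)\,b_I$, with $\chi_I=\chi_{I,s}(Kx)$, and with a gradient bound comparable to $K^{s-1}$. Call $v^s$ the resulting map and put $f^s=f^{s-1}+v^s$. Then $\|v^s\|\lesssim1$ and $\|Df^s\|\lesssim K^s$.

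Take $g=f^\ell$. The form $\beta+\sum_s\Gamma(f^{s-1},v^s)$ is a primitive of $(dg)^k$. By \eqref{eq:split} and Lemma \ref{le:step}, it is the sum of an exact form and a smooth form $\gamma$ with $\|\gamma\|\lesssim1/K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exist}]
We may assume that $g\in C_c^\infty(\R^n,\R^N)$. The inequality $\alpha<\alpha_*$ is equivalent to $\alpha<(1-\alpha)(m+1/\ell)$. So we can choose $\nu\in(0,1/\ell)$, $b\in(1,2)$ and $\tau$, all independent of $N$, such that
\begin{equation}\label{eq:param}
b\alpha<(1-\alpha)(m+\nu),\qquad0<\tau<(b-1)(1-\ell\nu).
\end{equation}
For a large $L_0$, set $L_{q+1}=L_q^b$ and $r_q=L_q^{-m-\nu}$. From now on subscripts count the stages, and $C,C_1,C_2$ denote constants independent of $q$ and $L_0$. We construct pairs $(f_q,\beta_q)$ with
\begin{equation}\label{eq:ind}
\|Df_q\|\leq L_q,\qquad\|\beta_q\|\leq L_q^{-\nu}.
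\end{equation}

To start, apply Proposition \ref{pr:stage} to the pair $(g,\,g\,(dg)^m)$, with $L$ fixed so large that the displacement is less than $\sigma/2$. For each $K\geq1$ we obtain a pair $(f_0,\beta_0)$ with $\|f_0-g\|<\sigma/2$, $\|Df_0\|\leq C_1K^\ell$ and $\|\beta_0\|\leq C_1/K$. Choose $K$ by $C_1K^\ell=L_0$. Since $\ell\nu<1$, \eqref{eq:ind} holds for $q=0$ if $L_0$ is large.

Fix $\phi\in C_c^\infty(\R^n,\R^n)$ with $\phi=\id$ on $\overline\Om$. Given $(f_q,\beta_q)$, take a matrix $A_q\in[0,1]^{N\times n}$, arbitrary for the moment, and let
\[
g_q=f_q+r_qA_q\phi .
\]
For large $L_0$ we have $\|Dg_q\|\leq2L_q\leq L_q^{1+\tau}$. By \eqref{eq:Gamma}, $g_q$ belongs to a pair whose form has norm at most $C_2L_q^{-\nu}$, with $C_2\geq1$. Apply Proposition \ref{pr:stage} to that pair with
\[
L=L_q^{1+\tau},\qquad\ve=C_2L_q^{-\nu},\qquad K=C_0C_2L_q^{\nu(b-1)} .
\]
The resulting pair $(f_{q+1},\beta_{q+1})$ satisfies
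\[
\|\beta_{q+1}\|\leq L_q^{-\nu b},\qquad\|Df_{q+1}\|\leq CL_q^{1+\tau+\ell\nu(b-1)},\qquad\|f_{q+1}-g_q\|\leq Cr_qL_q^{-\tau}.
\]
By \eqref{eq:param}, this gives \eqref{eq:ind} for $q+1$ when $L_0$ is large.

We have $\|f_{q+1}-f_q\|\leq Cr_q$, and by interpolation
\[
[f_{q+1}-f_q]_\alpha\leq Cr_q^{1-\alpha}L_{q+1}^\alpha=CL_q^{b\alpha-(1-\alpha)(m+\nu)} .
\]
The exponent is negative, so $f_q$ converges in $C^\alpha$ to a map $f$. Property i) holds if $L_0$ is large. Property ii) holds because $M(f)=\lim d\beta_q=0$. Since $r_{q+1}\leq r_qL_q^{-\tau}$, we also have
\begin{equation}\label{eq:tail}
\|f-g_q\|\leq Cr_qL_q^{-\tau}.
\end{equation}

We now prove iii), first under the stronger assumption $N>8n(m+3)/\tau$. Let $Z_q$ be an $L_q^{-m-3}$-dense subset of $\overline\Om$ with at most $CL_q^{n(m+3)}$ points. We claim that $A_q$ can be chosen so that
\begin{equation}\label{eq:sep}
|g_q(x)-g_q(y)|\geq r_qL_q^{-\tau/2}\qquad\text{for all }x,y\in Z_q\text{ with }|x-y|\geq L_q^{-\tau/4}.
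\end{equation}
If the inequality fails for one such $x,y$, each row of $A_q$ lies in a given slab of width at most $2L_q^{-\tau/4}$. So the matrices that violate \eqref{eq:sep} have measure at most $CL_q^{2n(m+3)-N\tau/4}$. This is less than $1$ for large $L_0$, which proves the claim.

Let $x\neq y$ be points of $\overline\Om$. For large $q$, \eqref{eq:sep} applies to their nearest points in $Z_q$. Passing to the nearest point changes $g_q$ by at most $2L_q^{-m-2}\leq2r_qL_q^{-\tau}$. Together with \eqref{eq:tail}, this gives
\[
|f(x)-f(y)|\geq r_q\bigl(L_q^{-\tau/2}-CL_q^{-\tau}\bigr)>0
\]
for large $q$. Hence $f$ is injective.

Finally, we pass to any $N>2n/\alpha_*$ by a generic linear projection, a standard device (see \cite{HK}). Increasing $\alpha$, we may assume that $N\alpha>2n$. For large $N'$, the case just treated provides an injective $C^\alpha$ map $(f',f''):\overline\Om\to\R^N\times\R^{N'}$ of distributional rank at most $m$, with $|f'-g|<\sigma/2$. For $B\in[0,1]^{N\times N'}$ let $f=f'+Bf''$. This map satisfies ii), and it satisfies i) when $B$ is small.

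If $f(x)=f(y)$ and $x\neq y$, then $f''(x)\neq f''(y)$. So $(x,y)$ belongs to one of the sets
\[
P_j=\{(x,y)\in\overline\Om\times\overline\Om:|f''(x)-f''(y)|\geq1/j\},\qquad j=1,2,\dots
\]
Cover $P_j$ by $C\delta^{-2n}$ balls of radius $\delta$ centred in $P_j$. If $f$ identifies a pair in $P_j$, then one of the centres $(x,y)$ satisfies
\[
\bigl|f'(x)-f'(y)+B\bigl(f''(x)-f''(y)\bigr)\bigr|\leq C\delta^\alpha .
\]
The matrices $B$ for which this happens have measure at most $C\delta^{-2n}(j\delta^\alpha)^N$, which tends to $0$ with $\delta$. Therefore $f$ is injective for almost every $B$, and in particular for some small $B$. Since $\overline\Om$ is compact, $f$ is then a homeomorphism onto its image.
\end{proof}

\end{document}
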